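\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\title[Free boundaries for analytic obstacles]{Size and structure of the free boundary\\ for arbitrary analytic obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the obstacle problem \(\Delta u=f\,\id_{\{u>0\}}\), \(u\ge0\), without the usual hypothesis that \(f\) is positive. When \(f\) is real analytic, or smooth with no zero of infinite order, we prove in every dimension \(n\) that the free boundary has locally finite \(\Ha^{n-1}\) measure, with a bound independent of the solution. In the plane we show that the blow-up is unique at every free-boundary point. If moreover \(f\ge0\) is analytic, a generic planar free boundary consists of finitely many curves, analytic except at finitely many corners with openings of the form \(\pi/(2m+1)\).

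The proofs build on the analysis of degenerate polynomial forcing terms that De Lellis, De Philippis, and Figalli used for traces of minimal graphs. The results are sharp in two respects: one zero of infinite order can make the measure infinite, and corners cannot be removed by a generic perturbation of the boundary values.
\end{abstract}

\maketitle

\section{Introduction}

Consider a domain \(\Omega\subset\R^n\), \(n\ge2\), a smooth obstacle \(\varphi\), and a solution \(U\) of the obstacle problem \(\min\{-\Delta U,U-\varphi\}=0\). The gap \(u=U-\varphi\) satisfies
\begin{equation}\label{e:main}
Lu=f\,\id_{\{u>0\}},\qquad u\ge0\qquad\text{in }\Omega,
\end{equation}
with \(L=\Delta\) and \(f=-\Delta\varphi\). Its free boundary is \(\Gamma(u):=\Omega\cap\partial\{u>0\}\). More generally, we allow
\[
L=a_{ij}\partial_{ij}+b_i\partial_i,\qquad \lambda^{-1}I\le a=a^T\le\lambda I,\qquad \|a\|_{C^{0,1}}+\|b\|_{C^{0,1}}\le\lambda ,
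\]
and solutions are understood to lie in \(W^{2,p}_{\mathrm{loc}}\) for all \(p<\infty\). This includes, locally, the obstacle problem for minimal graphs. Indeed, Lipschitz solutions of that problem are \(C^{1,1}_{\mathrm{loc}}\) by~\cite{BK}, so the gap solves~\eqref{e:main} with \(-f\) equal to the mean curvature of the obstacle.

The classical theory rests on the assumption \(f>0\), under which it gives the following picture.

\begin{thm}[Brezis--Kinderlehrer~\cite{BK}, Caffarelli~\cite{C77,C81,C98}, Kinderlehrer--Nirenberg~\cite{KN}]\label{t:classical}
Let \(L=\Delta\) and let \(f\) be smooth and positive. Then \(\Gamma(u)\) has locally finite \(\Ha^{n-1}\) measure. At each \(x\in\Gamma(u)\), the functions \(r^{-2}u(x+ry)\) converge as \(r\downarrow0\) either to \(\frac12f(x)(e\cdot y)_+^2\) with \(|e|=1\) (regular points) or to a nonnegative quadratic form with Laplacian \(f(x)\) (singular points). Near a regular point \(\Gamma(u)\) is a smooth hypersurface, which is analytic if \(f\) is.
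\end{thm}

For positive analytic \(f\) in the plane, Sakai~\cite{Sak} described the singularities completely. Schaeffer~\cite{Sch} conjectured that singular points are generically absent; for \(f\equiv1\) this was proved by Monneau~\cite{Mon} when \(n=2\) and by Figalli, Ros-Oton, and Serra~\cite{FRS} when \(n\le4\).

Some hypothesis on \(f\) is needed: every closed set is the zero set of a smooth \(u\ge0\), and such a \(u\) solves~\eqref{e:main} with \(f=\Delta u\). The natural question is whether analyticity of the obstacle can replace positivity of \(f\). For the thin and fractional obstacle problems, Focardi and Spadaro~\cite{FS} proved that analytic obstacles give free boundaries of finite measure. For~\eqref{e:main}, the results we know near zeros of \(f\) require a special forcing or a special solution. Yeressian proved nondegeneracy when \(f\) is bounded below by a power of the distance to a subspace~\cite{Y15}, and analyzed the planar problem with \(f=|x_1|\) in~\cite{Y16}; see also Liu~\cite{Liu}. Salo and Shahgholian~\cite{SS} allow \(u\) and \(f\) to change sign but assume that the support of \(u\) is a Lipschitz domain. They prove that blow-ups are homogeneous, and classify them in the plane when the leading term of \(f\) is harmonic. Most recently, De Lellis, De Philippis, and Figalli~\cite{DDF} treated planar solutions that are monotone in \(x_2\), with an analytic forcing depending only on \(x_1\), and deduced the Lipschitz regularity of traces of minimal graphs.

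In this paper we make no assumption on the solution or on the shape of \(\{f=0\}\). We say that a smooth function has \emph{finite type} if it has no zero of infinite order. A real-analytic \(f\) has finite type unless \(f\equiv0\), in which case \(\Gamma(u)=\emptyset\) by the strong maximum principle. Thus our main result covers every analytic obstacle.

\begin{thm}\label{thm:main}
Let \(f\in C^\infty(\Omega)\) have finite type and let \(u\) solve~\eqref{e:main}. Then:
\begin{enumerate}
\item[(i)] For every compact \(F\subset\Omega\) and every \(\eps\in(0,1)\), the set \(\Gamma(u)\cap F\) can be covered by \(C\eps^{1-n}\) balls of radius \(\eps\), where \(C\) depends only on \(F,\Omega,f,\lambda\). In particular \(\Gamma(u)\) has locally finite \(\Ha^{n-1}\) measure and \(\{u=0\}\) has locally finite perimeter.
\item[(ii)] Let \(n=2\) and \(x\in\Gamma(u)\), and let \(N\ge0\) be the vanishing order of \(f\) at \(x\). There are an \((N+2)\)-homogeneous function \(Q\), possibly zero, and \(\eta>0\) such that
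\[
u(x+y)=Q(y)+O\bigl(|y|^{N+2}\,\bigl|\log|y|\bigr|^{-\eta}\bigr)\qquad\text{as }y\to0 .
\]
Moreover \(\Gamma(u)\) has only finitely many tangent rays at \(x\).
\end{enumerate}
\end{thm}

For superharmonic obstacles in the plane we also determine what becomes of Schaeffer's conjecture.

\begin{thm}\label{thm:generic}
Let \(\Omega\subset\R^2\) be a smooth bounded domain, let \(f\ge0\) be bounded, real analytic, and not identically zero, and let \(0\le g\in C(\partial\Omega)\). For \(t>0\) let \(u^t\) solve~\eqref{e:main} with \(L=\Delta\) and boundary values \(g+t\). Then, for almost every \(t\):
\begin{enumerate}
\item[(i)] \(\Gamma(u^t)\) is a finite union of disjoint piecewise \(C^1\) Jordan curves, which meet \(\{f=0\}\) at finitely many points and are analytic elsewhere.
\item[(ii)] Near each of these points \(\{f=0\}\) is an analytic arc on which \(f\) vanishes to a constant order \(2m\), and \(\{u^t>0\}\) has a corner of opening \(\pi/(2m+1)\) bisected by this arc.
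\end{enumerate}
\end{thm}

\begin{remark}[Sharpness]
The function \(u=e^{-1/|x|^2}\sin^2(|x|^{1-n})\) is smooth and solves~\eqref{e:main} with \(L=\Delta\) and \(f=\Delta u\). This \(f\) is analytic and nontrivial away from the origin, which is therefore its only zero of infinite order. The free boundary contains the spheres \(\{|x|^{n-1}=1/(j\pi)\}\), whose total measure is infinite. We show in Remark~\ref{r:corner} that the corners of Theorem~\ref{thm:generic} do occur for a set of \(t\) of positive measure.
\end{remark}

\begin{remark}[Connection to traces of minimal graphs]
We take from~\cite{DDF} the treatment of a zero of an analytic forcing: freeze \(f\) to its leading polynomial and apply Weiss' formula~\cite{W} with the corresponding homogeneity (see also~\cite{Y16,SS}). We also take from there the use of a holomorphic gradient map with boundary values on a fixed curve, the cone barrier for a monotone variation, and the corner of opening \(\pi/(2m+1)\). In~\cite{DDF} monotonicity leaves a finite list of blow-ups. There is no such list here: for \(f=|y|^2\), every rotation of \(\frac12(y_1)_+^2(y_2)_+^2\) is a solution.

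Two arguments replace the classification. For Theorem~\ref{thm:main}(i), summing the classical estimate over a Whitney decomposition of \(\{f\ne0\}\) can diverge logarithmically. We integrate Weiss' formula over all centers in the zero sets of \(f\) and of its derivatives, and show that each Whitney ball centered on the free boundary uses up a definite part of this finite integral. The principle that few scales are far from homogeneous, and that several centers of homogeneity force a symmetry, is that of quantitative stratification~\cite{CN}. For Theorem~\ref{thm:main}(ii), we prove a {\L}ojasiewicz inequality for the area enclosed by the normalized complex gradient. This is modeled on the isoperimetric inequality for holomorphic curves~\cite{MS}, and convergence follows from it as in~\cite{Sim}; compare~\cite{CSV} for \(f\equiv1\). The passage to almost every \(t\) in Theorem~\ref{thm:generic} follows the strategy of~\cite{Mon,FRS}.
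\end{remark}

The paper is arranged as follows. Section~\ref{sec:scales} collects classical estimates and fixes the normalization of the forcing. Section~\ref{sec:weiss} proves the homogeneity estimate, which Section~\ref{sec:packing} turns into a packing bound. Planar blow-ups and monotone families are studied in Sections~\ref{sec:planar} and~\ref{sec:families}. The two theorems are proved in Section~\ref{sec:proofs}.

\subsection*{AI declaration}
This manuscript was written by an AI system and has not been refereed.

\section{Classical estimates and the scales of the forcing}\label{sec:scales}

We start with the part of the classical theory that we need at unit scale. Part (c) is the estimate of~\cite{C81}, and we recall its proof because of the variable coefficients.

\begin{lem}\label{l:classical}
Let \(R\ge1\) and let \(u\) solve~\eqref{e:main} in \(B_{2R}\), with \(\|f\|_{C^{0,1}}\le A\). Assume that \(u\) vanishes somewhere in \(\overline B_R\). Then, with constants depending only on \(n,\lambda,R,A\):
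\begin{enumerate}
\item[(a)] \(\|u\|_{C^{1,1}(B_{3R/2})}\le C\);
\item[(b)] \(f\ge0\) on \(\Gamma(u)\);
\item[(c)] if \(f\ge\frac12\) and \(0<\eps\le1\), then \(\sup_{B_\eps(y)}u\ge c\eps^2\) for all \(y\in\Gamma(u)\cap B_R\), and \(\Gamma(u)\cap B_R\) can be covered by \(C\eps^{1-n}\) balls of radius \(\eps\).
\end{enumerate}
\end{lem}

\begin{proof}
The Harnack inequality~\cite[Chapter~9]{GT} gives \(u\le C\dist(\cdot,\{u=0\})^2\) in \(B_{7R/4}\). Schauder estimates in balls contained in \(\{u>0\}\) then give (a). If \(f<0\) near a zero of \(u\), then \(u\) vanishes nearby by the strong maximum principle, which proves (b).

The lower bound in (c) follows from the maximum principle for \(u-c|\cdot-y'|^2\) in \(B_\eps(y')\cap\{u>0\}\), letting \(y'\to y\) within \(\{u>0\}\). Next, \(v=\partial_lu\) is Lipschitz, vanishes on \(\{u=0\}\), and by (a) satisfies \(|\partial_i(a_{ij}\partial_jv)|\le C\) in \(\{u>0\}\cap B_{3R/2}\). We test with a cutoff times \(\operatorname{sgn}(v)\min\{(|v|-s)_+,\eps\}\) and let \(s\downarrow0\), obtaining
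\[
\int_{\{|v|<\eps\}\cap B_{5R/4}}|\nabla v|^2\le C\eps .
\]
For small \(\eps\) the equation gives \(|D^2u|\ge c\) on \(S_\eps:=\{u>0,\ |\nabla u|<\eps\}\cap B_{5R/4}\), so \(|S_\eps|\le C\eps\). By (a) and the lower bound, each \(B_\eps(y)\) with \(y\in\Gamma(u)\cap B_R\) contains a ball of radius \(c\eps\) lying in \(S_{C\eps}\). Hence a disjoint family of such balls \(B_\eps(y)\) has at most \(C\eps^{1-n}\) elements, and (c) follows.
\end{proof}

We now localize. Fix a point of \(\Omega\), taken as the origin, and let \(N\) be the vanishing order of \(f\) there. The unit vectors \(e\) with \(\partial_e^Nf(0)\ne0\) form a nonempty open set. Among them we choose a finite set \(\mathcal E\) on which no nonzero homogeneous polynomial of degree at most \(N\) vanishes identically. After a dilation, \(\overline B_2\subset\Omega\) and
\begin{equation}\label{e:type}
|\partial_e^Nf|\ge c>0\quad\text{in }B_2,\qquad\text{for all }e\in\mathcal E .
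\end{equation}
Through Section~\ref{sec:packing}, constants may depend on \(f\), \(\mathcal E\), and \(\lambda\), but not on \(u\) or on the particular operator \(L\).

For \(x\in B_1\), let \(P_{x,j}\) be the term of degree \(j\) in the Taylor series of \(f(x+\cdot)\), and set
\[
m_j(x):=\max_{\partial B_1}|P_{x,j}|,\qquad M(x,r):=\max_{0\le j\le N}m_j(x)r^j .
\]
By~\eqref{e:type}, \(M(x,r)\ge cr^N\). For \(r\le1\), the rescalings
\[
f_{x,r}(y):=\frac{f(x+ry)}{M(x,r)},\qquad u_{x,r}(y):=\frac{u(x+ry)}{r^2M(x,r)}
\]
satisfy an equation of the form~\eqref{e:main} with the same \(\lambda\). Taylor's theorem gives
\begin{equation}\label{e:taylor}
\Bigl\|f_{x,r}-\sum_{j=0}^N\frac{r^jP_{x,j}}{M(x,r)}\Bigr\|_{C^{N+1}(B_R)}\le C_R\,r\qquad\text{if }R\ge1,\ Rr\le1 .
\end{equation}
The polynomials appearing here lie in a compact set of nonzero polynomials. In particular,
\begin{equation}\label{e:compare}
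M(x',r')\le C_RM(x,r)\qquad\text{if }x'\in B_1\text{ and }|x'-x|,\ r'\le Rr\le1 .
\end{equation}
Writing \(\delta(x):=\dist(x,\{u=0\})\), Lemma~\ref{l:classical}(a) also gives
\begin{equation}\label{e:growth}
\|u_{x,r}\|_{C^{1,1}(B_R)}\le C_R\qquad\text{if }\delta(x)\le Rr\le\tfrac12 .
\end{equation}

\section{Homogeneity at all centers and scales}\label{sec:weiss}

In this section we apply Weiss' formula at an arbitrary center, which need not be a free-boundary point or a zero of \(f\). The dominant Taylor term of \(f\) then changes with the scale, but at most \(N\) times. We measure the failure of homogeneity about \(x\) by
\[
\D_u(x,y):=\min_{d\in\{2,\dots,N+2\}}\bigl|(y-x)\cdot\nabla u(y)-d\,u(y)\bigr| .
\]

\begin{prop}\label{p:weiss}
There are \(C,r_0>0\) such that, for every \(x\in B_1\),
\[
I(x):=\int_{\{\delta(x)/2<|y-x|<r_0\}}\frac{\D_u(x,y)^2}{|y-x|^{n+4}\,M(x,|y-x|)^2}\,dy\le C .
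\]
\end{prop}

\begin{proof}
The substitution \(y=x+a(x)^{1/2}y'\) preserves \(\D_u\), and changes lengths and the numbers \(m_j\) by bounded factors. We may therefore assume that the center is \(0\) and \(a(0)=I\), provided we bound the integral over \(\{c\delta<|y|<Cr_0\}\), with \(c,C\) depending on \(\lambda\). We drop the center from the notation.

For \(0\le k\le N\), the radii \(r\in(c\delta,Cr_0)\) with \(M(r)=m_kr^k\) form an interval \(J\). It suffices to treat one such nonempty interval. Put
\[
d:=k+2,\qquad P:=P_k/m_k,\qquad v_r(y):=\frac{u(ry)}{m_kr^d}.
\]
If \(r_0\) is small, \eqref{e:growth} bounds \(v_r\) in \(C^{1,1}(B_1)\) for \(r\in J\). Hence, by~\eqref{e:taylor} and the Lipschitz continuity of \(a\),
\[
|\Delta v_r-P|\le C\omega(r)\quad\text{in }B_1\cap\{v_r>0\},\qquad \omega(r):=r+\sum_{j\ne k}\frac{m_j}{m_k}\,r^{j-k}.
\]
Each term of the sum is a multiple of a nonzero integer power of \(r\), and is at most \(1\) on \(J\). Therefore \(\int_J\omega(r)\,dr/r\le N+1\), whatever the values of the \(m_j\).

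Consider the bounded function
\[
W(r):=\int_{B_1}\bigl(|\nabla v_r|^2+2Pv_r\bigr)-d\int_{\partial B_1}v_r^2,\qquad r\in J .
\]
The derivative \(\dot v:=r\partial_rv_r=y\cdot\nabla v_r-d\,v_r\) is bounded and vanishes on \(\{v_r=0\}\). An integration by parts gives
\[
rW'(r)=2\int_{\partial B_1}\dot v^2+2\int_{B_1}(P-\Delta v_r)\,\dot v\ \ge\ 2\int_{\partial B_1}\dot v^2-C\omega(r).
\]
Thus \(\int_J\int_{\partial B_1}\dot v^2\,dr/r\le C\). Since \(|\dot v(y)|\ge\D_u(0,ry)/(r^2M(r))\), this is the required bound in polar coordinates.
\end{proof}

\section{Packing of the nondegenerate balls}\label{sec:packing}

We now assume \(N\ge1\). For \(z\in B_1\), define \(\rho(z)\ge0\) by
\[
\sum_{j=1}^Nm_j(z)\,(10\rho(z))^j=\tfrac14|f(z)| .
\]
Then \(\rho\le C|f|^{1/N}\), and \(\rho\) vanishes exactly where \(f\) does. If \(z\in\Gamma(u)\) and \(r=\rho(z)\) is positive and small, then~\eqref{e:taylor} and Lemma~\ref{l:classical}(b) give
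\begin{equation}\label{e:whitney}
M(z,r)=f(z),\qquad f_{z,r}\ge\tfrac12\quad\text{in }B_{10}.
\end{equation}
So the classical theory applies at scale \(\rho(z)\), and our task is to count the corresponding balls.

The centers at which we use Proposition~\ref{p:weiss} are distributed according to the Borel measure
\[
\mu(S):=\sum_{e\in\mathcal E}\sum_{j=0}^{N-1}\int_{e^\perp}\#\bigl(S\cap B_1\cap\{\partial_e^jf=0\}\cap(\xi+\R e)\bigr)\,d\Ha^{n-1}(\xi).
\]
By~\eqref{e:type} and Rolle's theorem each cardinality is at most \(N\), so \(\mu(\R^n)\le C\). We write \(\mu_{z,r}(S):=r^{1-n}\mu(z+rS)\). The next lemma shows that \(\mu\) charges every region in which \(f\) is far from constant.

\begin{lem}\label{l:measure}
Let \(z_i\in B_{1/2}\) and \(r_i\downarrow0\), with \(r_i\ge\rho(z_i)\). Along a subsequence, \(f_{z_i,r_i}\) converges in \(C^N_{\mathrm{loc}}\) to a nonconstant polynomial \(P\), and there is an affine hyperplane \(H\) such that
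\[
\liminf_{i\to\infty}\mu_{z_i,r_i}(O)>0\qquad\text{for every open set \(O\) that meets \(H\).}
\]
\end{lem}

\begin{proof}
Convergence to a polynomial follows from~\eqref{e:taylor}. Since \(r_i\ge\rho(z_i)\), we have \(M(z_i,r_i)\le C\max_{j\ge1}m_j(z_i)r_i^j\), so \(k:=\deg P\) lies between \(1\) and \(N\). Choose \(e\in\mathcal E\) at which the top-degree part of \(P\) is nonzero. Then \(\partial_e^{k-1}P\) is affine with nonzero slope in the direction \(e\), and we let \(H\) be its zero set. Fix a small disk in \(H\cap O\). For large \(i\), the intermediate value theorem gives a zero of \(\partial_e^{k-1}f_{z_i,r_i}\) in a fixed bounded subset of \(O\) on each line parallel to \(e\) through this disk.
\end{proof}

A first consequence controls the set where the classical scale is too small to be useful.

\begin{lem}\label{l:small}
For small \(\eps\), the set \(\{\rho\le\eps\}\cap B_{1/2}\) can be covered by \(C\eps^{1-n}\) balls of radius \(\eps\).
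\end{lem}

\begin{proof}
There is \(K\) such that \(\mu_{z,\eps}(B_K)\ge1/K\) whenever \(z\in B_{1/2}\) and \(\rho(z)\le\eps\le1/K\), since otherwise Lemma~\ref{l:measure} would fail along a sequence. As \(\mu\) is finite, a disjoint family of such balls \(B_{K\eps}(z)\) has at most \(C\eps^{1-n}\) elements.
\end{proof}

The second consequence is the main step. Near a free-boundary point where \(f>0\), the solution cannot be homogeneous about all the nearby centers.

\begin{lem}\label{l:defect}
There is \(K>2\) with the following property. If \(z\in\Gamma(u)\cap B_{1/2}\) and \(0<r=\rho(z)\le1/K\), then
\[
\int_{\{2<|x|<K\}}\int_{B_1}\D_{u_{z,r}}(x,y)^2\,dy\,d\mu_{z,r}(x)\ge\frac1K .
\]
\end{lem}

\begin{proof}
Suppose that the inequality fails with \(K=i\), for operators \(L_i\), solutions \(u_i\), and points \(z_i\). Put \(r_i:=\rho(z_i)\) and let \(P\), \(H\) be given by Lemma~\ref{l:measure}. By~\eqref{e:growth}, a subsequence of \((u_i)_{z_i,r_i}\) converges in \(C^1_{\mathrm{loc}}\) to a function \(Q\ge0\) with \(Q(0)=0\) and
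\[
\bar a_{jl}\partial_{jl}Q=P\qquad\text{in }\{Q>0\},
\]
for a constant positive definite matrix \(\bar a\). By~\eqref{e:whitney} and Lemma~\ref{l:classical}(c), \(P\ge\frac12\) and \(Q\not\equiv0\) in \(B_1\).

Let \(x\in H\setminus\overline B_2\). Then \(\D_Q(x,\cdot)=0\) in \(B_1\). Otherwise the inner integrals would be bounded below on a fixed neighborhood of \(x\), whose measure is bounded below by Lemma~\ref{l:measure}. Since \(Q\) is analytic in \(\{Q>0\}\), on each component of \(B_1\cap\{Q>0\}\) there is a single integer \(d\) with
\begin{equation}\label{e:euler}
(y-x)\cdot\nabla Q(y)=d\,Q(y).
\end{equation}
Applying \(\bar a_{jl}\partial_{jl}\) we find \((y-x)\cdot\nabla P=(d-2)P\). Hence \(d-2=\deg P\ge1\) and \(P(x)=0\). In particular \(d\) depends neither on the component nor on \(x\), and \(P\) vanishes on \(H\), so that \(H\cap B_1=\emptyset\).

Identity~\eqref{e:euler} is trivial on \(\{Q=0\}\) and is affine in \(x\), so it holds for all \(x\in H\) and \(y\in B_1\). Subtracting two instances shows that, in \(B_1\), \(Q\) depends only on \(\ell=\dist(\cdot,H)>0\). Then~\eqref{e:euler} reads \(\ell Q'=d\,Q\). Since \(Q(0)=0\), we get \(Q\equiv0\) in \(B_1\), a contradiction.
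\end{proof}

Comparing this lower bound with Proposition~\ref{p:weiss} gives the packing estimate.

\begin{prop}\label{p:packing}
There are \(C,r_1>0\) such that every disjoint family of balls \(B_{\rho(z_i)}(z_i)\), with \(z_i\in\Gamma(u)\cap B_{1/2}\) and \(0<\rho(z_i)\le r_1\), satisfies
\[
\sum_i\rho(z_i)^{n-1}\le C .
\]
\end{prop}

\begin{proof}
Choose \(r_1\le r_0/(K+1)\) so small that~\eqref{e:whitney} holds, and let \(B_r(z)\) be one of the balls. If \(2r<|x-z|<Kr\) and \(y\in B_r(z)\), then
\[
\tfrac12\delta(x)\le\tfrac12|x-z|<|y-x|<(K+1)r\le r_0,
\]
and \(M(x,|y-x|)\le CM(z,r)\) by~\eqref{e:compare}. Scaling back Lemma~\ref{l:defect}, these pairs \((x,y)\) contribute at least \(c\,r^{n-1}\) to the double integral \(\int I\,d\mu\). Disjoint balls give disjoint sets of pairs, so
\[
c\sum_i\rho(z_i)^{n-1}\le\int I\,d\mu\le C\mu(\R^n)\le C.\qedhere
\]
\end{proof}

\section{Planar blow-ups}\label{sec:planar}

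In this section \(n=2\) and \(0\in\Gamma(u)\), and constants may depend on \(u\). After a linear change of variables, \(a(0)=I\). Put \(d:=N+2\) and \(P:=P_{0,N}\), and identify \(\R^2\) with \(\mathbb C\). By~\eqref{e:growth},
\[
u+|z||\nabla u|+|z|^2|D^2u|\le C|z|^d,\qquad\text{and so}\qquad \Delta u=P+O(|z|^{N+1})\quad\text{in }\{u>0\}.
\]
Let \(\psi\) be a real \(d\)-homogeneous polynomial with \(\Delta\psi=P\). For \(z=e^{s+i\theta}\) near the origin, define
\[
\gamma(\theta):=z^{1-d}\,\partial_z\psi,\qquad \zeta(s,\theta):=z^{1-d}\,\partial_z(\psi-u).
\]
Then \(\gamma\) is a real-analytic loop, possibly with cusps and self-intersections, and \(\zeta\) is bounded and Lipschitz on a half-cylinder \(\{s\le s_0\}\). Since \(\zeta_s+i\zeta_\theta=\frac12\bar zz^{1-d}(P-\Delta u)\),
\begin{equation}\label{e:CR}
\zeta=\gamma\quad\text{on }\{u=0\},\qquad \zeta_\theta=i\zeta_s+O(e^s)\quad\text{on }\{u>0\}.
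\end{equation}
We compare the signed area enclosed by the loop \(\zeta(s,\cdot)\) with the length of its free part:
\[
A(s):=\frac12\int_0^{2\pi}\im(\bar\zeta\zeta_\theta)\,d\theta,\qquad \ell(s):=\int_{\{\theta\,:\,u(e^{s+i\theta})>0\}}|\zeta_\theta|\,d\theta .
\]

\begin{lem}\label{l:isoperimetric}
There are a finite set \(V\subset\R\) and \(p\in(1,2]\) such that \(\dist(A(s),V)\le C\ell(s)^p\) for all \(s\le s_0\). If \(N=0\), one can take \(p=2\).
\end{lem}

\begin{proof}
Note that \(\ell\) is bounded. If \(u>0\) on the whole circle, then \(|A|\le\ell^2\), and it suffices to include \(0\) in \(V\). Otherwise the positivity set on the circle is a union of arcs \((\alpha_j,\beta_j)\subset[0,4\pi]\). On each of them \(\zeta\) joins \(\gamma(\alpha_j)\) to \(\gamma(\beta_j)\) by a path of length \(\ell_j\), and \(\sum\ell_j=\ell\). Replacing this path by its chord changes the area by at most \(\ell_j^2\). If \(A_\gamma\) denotes the signed area enclosed by \(\gamma\), we obtain
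\begin{equation}\label{e:area}
\Bigl|A-A_\gamma-\sum_jG(\alpha_j,\beta_j)\Bigr|\le\ell^2,\qquad
G(\alpha,\beta):=\frac12\im\bigl(\overline{\gamma(\alpha)}\gamma(\beta)\bigr)-\frac12\int_\alpha^\beta\im(\bar\gamma\gamma') .
\end{equation}
The function \(G\) is real analytic. With \(w:=\gamma(\alpha)-\gamma(\beta)\), its derivatives are
\[
\partial_\alpha G=\tfrac12\im\bigl(\bar w\,\gamma'(\alpha)\bigr),\qquad \partial_\beta G=\tfrac12\im\bigl(\bar w\,\gamma'(\beta)\bigr).
\]
The {\L}ojasiewicz gradient inequality~\cite{Loj} states that \(|G-G(q)|\le C|\nabla G|^p\) near any critical point \(q\), for some \(p\in(1,2]\). By compactness there are a finite set \(V_0\ni0\) and a single \(p\) with
\begin{equation}\label{e:loj}
\dist(G(\alpha,\beta),V_0)\le C|\gamma(\alpha)-\gamma(\beta)|^p\qquad\text{on }[0,4\pi]^2 .
\end{equation}
Let \(v_j\in V_0\) be closest to \(G(\alpha_j,\beta_j)\). Since \(G\) vanishes on the diagonal, \(v_j=0\) whenever \(\beta_j-\alpha_j\) is below a fixed threshold. So only a bounded number of the \(v_j\) are nonzero, and \(A_\gamma+\sum v_j\) lies in a fixed finite set. The conclusion follows from~\eqref{e:area}, \eqref{e:loj}, and \(\sum\ell_j^p\le\ell^p\).

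If \(N=0\), take \(\psi=f(0)|z|^2/4\), so that \(\gamma=f(0)e^{-2i\theta}/4\). With \(\omega=\beta-\alpha\), the function \(G\) is a multiple of \(2\omega-\sin2\omega\), while \(|w|=\frac12f(0)|\sin\omega|\). Hence~\eqref{e:loj} holds with \(p=2\).
\end{proof}

Since \(\zeta\) is almost holomorphic where \(u>0\), the area is almost monotone, and the lemma forces convergence.

\begin{prop}\label{p:unique}
As \(r\downarrow0\), the functions \(u_r:=r^{-d}u(r\,\cdot)\) converge in \(C^1_{\mathrm{loc}}\) to a \(d\)-homogeneous solution \(Q\ge0\) of \(\Delta Q=P\,\id_{\{Q>0\}}\). For some \(\eta>0\),
\[
\|u_r-Q\|_{C^1(B_1)}\le C|\log r|^{-\eta},
\]
and the right-hand side can be replaced by \(Cr^\eta\) if \(N=0\).
\end{prop}

\begin{proof}
Let \(E(s):=\|\zeta_s(s,\cdot)\|_{L^2}\) and \(h:=E+e^s\). By~\eqref{e:CR}, \(\zeta_s=0\) almost everywhere on \(\{u=0\}\). Stokes' theorem and~\eqref{e:CR} then give, for almost every \(s\),
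\[
A'=\int_0^{2\pi}\im(\bar\zeta_s\zeta_\theta)\,d\theta\ge E^2-Ce^sE,\qquad \ell\le Ch .
\]
For a large constant \(C_1\), the bounded Lipschitz function \(A+C_1e^{2s}\) therefore has derivative at least \(ch^2\). It follows that \(A\) has a limit \(A_*\) as \(s\to-\infty\), and that \(h^2\) is integrable. Lemma~\ref{l:isoperimetric} then shows that \(A_*\in V\), and that \(|A-A_*|\le Ch^p\) for almost every sufficiently negative \(s\). The positive function \(\Phi:=A+C_1e^{2s}-A_*\) thus satisfies
\[
\Phi\le Ch^p,\qquad \Phi'\ge ch^2 .
\]
Hence \((\Phi^{1-1/p})'\ge ch\), so \(\int_{-\infty}^sE\le C\Phi(s)^{1-1/p}\). Also \(\Phi'\ge c\Phi^{2/p}\), so \(\Phi\le C|s|^{-p/(2-p)}\) if \(p<2\), and \(\Phi\le Ce^{cs}\) if \(p=2\).

Therefore \(\zeta(s,\cdot)\) converges in \(L^2\) at a rate that is a power of \(1/|s|\), respectively of \(e^s\). Interpolating with the Lipschitz bound, the same holds uniformly. Finally,
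\[
\partial_zu_r(z)=z^{d-1}\bigl(\gamma(\theta)-\zeta(s+\log r,\theta)\bigr),\qquad u_r(0)=0,
\]
which gives the convergence and its rate. The limit of the full family is homogeneous. It is locally \(C^{1,1}\) and satisfies \(\Delta Q=P\) where it is positive, so it solves the stated equation.
\end{proof}

The next lemma records what we need about the limit.

\begin{lem}\label{l:sectors}
Let \((\alpha,\beta)\) be an arc of the unit circle on which \(Q>0\), with \(Q=0\) at its endpoints. Then \(\gamma(\alpha)=\gamma(\beta)\), and either \(\beta-\alpha>\pi/d\) or \(P\) changes sign in the arc. In particular \(\{Q>0\}\) has finitely many components.
\end{lem}

\begin{proof}
In the sector over the arc, \(z^{1-d}\partial_z(\psi-Q)\) is holomorphic and \(0\)-homogeneous, hence constant. On the two sides it equals \(\gamma(\alpha)\) and \(\gamma(\beta)\). Next, \(q(\theta):=Q(e^{i\theta})\) solves \(q''+d^2q=P\), with \(q=q'=0\) at both endpoints. Therefore
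\[
\int_\alpha^\beta P(e^{i\theta})\sin\bigl(d(\theta-\alpha)\bigr)\,d\theta=0,
\]
which gives the alternative. The last claim follows because \(P\) has finitely many zeros on the circle.
\end{proof}

\section{Monotone families}\label{sec:families}

We now work under the assumptions of Theorem~\ref{thm:generic}. The sign of \(f\) makes the solutions subharmonic, and this yields nondegeneracy also at the zeros of \(f\).

\begin{lem}\label{l:nondegeneracy}
In the normalization~\eqref{e:type}, there are \(c,r_2>0\) such that every solution satisfies \(\sup_{B_r(y)}u\ge cr^{N+2}\) for all \(y\in\overline{\{u>0\}}\cap B_1\) and \(r\le r_2\).
\end{lem}

\begin{proof}
Suppose that \(v:=u_{y,r}\le\eps\) in \(B_1\). Testing the equation with a cutoff gives \(\int_{\{v>0\}\cap B_{3/4}}f_{y,r}\le C\eps\). By~\eqref{e:taylor}, \(f_{y,r}\ge0\) is close to a compact set of nonzero polynomials. Hence \(|\{v>0\}\cap B_{3/4}|\) is as small as we wish if \(\eps\) and \(r_2\) are small. The mean value inequality then gives \(v\le2^{-N-2}\eps\) in \(B_{1/2}\). Since \(M(y,r/2)\ge2^{-N}M(y,r)\), we get \(u_{y,r/2}\le\eps\) in \(B_1\). Iterating, \(u(y)=0\).

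Thus \(\sup_{B_r(y)}u\ge\eps r^2M(y,r)\ge cr^{N+2}\) whenever \(u(y)>0\), and we conclude by continuity.
\end{proof}

In particular, the blow-up \(Q\) of Proposition~\ref{p:unique} is nonzero, and \(u_r\) vanishes on any compact subset of the interior of \(\{Q=0\}\) once \(r\) is small.

By the comparison principle, \(u^t\) is nondecreasing in \(t\). We say that \(x\in\Gamma(u^t)\) has \emph{exponent} \(\sigma>0\) if, for some \(C\),
\begin{equation}\label{e:cleaning}
u^{t'}(y)=0\ \text{ and }\ |y-x|\le1/C\qquad\Longrightarrow\qquad t'\le t+C|y-x|^\sigma .
\end{equation}
A wide positivity sector gives a large exponent. The barrier is the one of~\cite{DDF}, with the increment in \(t\) in place of the monotone derivative.

\begin{lem}\label{l:cleaning}
Let \(x\in\Gamma(u^t)\), with blow-up \(Q\) of degree \(d\).
\begin{enumerate}
\item[(a)] If \(Q>0\) in an open sector of opening \(\omega\), then \(x\) has exponent \(\sigma\) whenever \(0<\sigma<d-\pi/\omega\).
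\item[(b)] If \(f(x)>0\) and \(x\) is a singular point, then \(x\) has some exponent \(\sigma>1\).
\end{enumerate}
\end{lem}

\begin{proof}
Let \(x=0\) and \(\tau:=t'-t>0\). The function \((u^{t'}-u^t)/\tau\) is nonnegative, harmonic in \(\{u^t>0\}\), and equal to \(1\) on \(\partial\Omega\). The set \(\{u^t>0\}\) contains a collar of \(\partial\Omega\), and each of its components meets this collar because \(u^t\) is subharmonic. A barrier in the collar and the Harnack inequality therefore bound the function from below on each compact subset of \(\{u^t>0\}\), by a positive constant independent of \(t'\).

Fix \(\omega'<\omega\), and measure \(\theta\) from the axis of the sector. By Proposition~\ref{p:unique}, \(u^t>0\) on \(\{0<r\le r_*,\ |\theta|\le\omega'/2\}\) for some \(r_*>0\). On this set the maximum principle gives
\begin{equation}\label{e:barrier}
u^{t'}-u^t\ge c\,\tau\,r^{\pi/\omega'}\cos(\pi\theta/\omega').
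\end{equation}
If \(u^{t'}(y)=0\) and \(r>|y|\) is small, then \(u^{t'}\le Cr^d\) in \(\overline B_r\) by~\eqref{e:growth}. Hence \(\tau\le Cr^{d-\pi/\omega'}\), and (a) follows on letting \(r\downarrow|y|\).

In case (b), \(Q\) is a nonnegative quadratic form, so we may take \(\omega=\pi\). By Proposition~\ref{p:unique}, \(|u^t-Q|\le Cr^{2+\eta}\) in \(B_r\), where we may assume \(\eta\le1\). Also \(\Delta(u^{t'}-Q)\le f-f(0)\le Cr\) in \(B_r\). On \(\partial B_r\) we use~\eqref{e:barrier} in the sector and \(u^{t'}\ge u^t\) elsewhere. The Poisson formula then gives
\[
u^{t'}-Q\ge c\,\tau\,r^{\pi/\omega'}-Cr^{2+\eta}\qquad\text{in }B_{r/2}.
\]
The left-hand side is nonpositive at any zero of \(u^{t'}\). This proves~\eqref{e:cleaning} with \(\sigma=2+\eta-\pi/\omega'\), which exceeds \(1\) for \(\omega'\) close to \(\pi\).
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

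We first combine the packing estimate with the classical bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), by compactness it suffices to treat a neighborhood, independent of \(u\), of a given point. We use the normalization~\eqref{e:type}. If \(N=0\), Lemma~\ref{l:classical} applies directly. Otherwise choose \(r_3\le\frac12\) so small that \(\rho\le r_1\) in \(B_{r_3}\).

By Vitali's lemma there are disjoint balls \(B_{\rho_i}(z_i)\), with \(z_i\in\Gamma(u)\cap B_{r_3}\) and \(\rho_i=\rho(z_i)>0\), such that the balls \(B_{5\rho_i}(z_i)\) cover \(\Gamma(u)\cap B_{r_3}\cap\{f\ne0\}\). If \(\rho_i\ge\eps\), then~\eqref{e:whitney} and Lemma~\ref{l:classical}(c), with \(R=5\), cover \(\Gamma(u)\cap B_{5\rho_i}(z_i)\) by \(C(\rho_i/\eps)^{n-1}\) balls of radius \(\eps\). By Proposition~\ref{p:packing} these add up to at most \(C\eps^{1-n}\) balls. The rest of \(\Gamma(u)\cap B_{r_3}\), including its part in \(\{f=0\}\), lies within \(5\eps\) of \(\{\rho\le\eps\}\cap B_{1/2}\), and Lemma~\ref{l:small} covers it. This proves the covering bound and hence the bound on \(\Ha^{n-1}\). A set whose topological boundary has locally finite \(\Ha^{n-1}\) measure has locally finite perimeter, so (i) follows.

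The expansion in (ii) is Proposition~\ref{p:unique}. In the coordinates of Section~\ref{sec:planar}, let \(y_i\in\Gamma(u)\setminus\{0\}\) tend to \(0\), with \(y_i/|y_i|\to e\). Then \(Q(e)=0\). If \(P(e)\ne0\), parts (b) and (c) of Lemma~\ref{l:classical}, applied to \(u_{|y_i|}\) near \(e\), show that \(e\in\partial\{Q>0\}\). Thus every tangent ray lies in \(\{P=0\}\cup\partial\{Q>0\}\), which contains only finitely many rays by Lemma~\ref{l:sectors}.
\end{proof}

For the generic result, we discard the parameters at which some point has exponent larger than one, and then inspect the remaining blow-ups.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The zero set \(Z\) of the nonnegative analytic function \(f\) has dimension at most one. Outside a countable set \(Z_0\), it is locally an analytic arc on which \(f\) vanishes to a constant even order.

\smallskip\noindent
\emph{Step 1: a null set of parameters.}
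Let \(\mathcal S\) be the set of pairs \((x,t)\) with \(x\in\Gamma(u^t)\) such that either \(x\in Z\) has an exponent \(\sigma>1\), or \(x\notin Z\) is singular. By Lemma~\ref{l:cleaning}(b) and~\eqref{e:cleaning}, \(\mathcal S\) is a countable union of pieces, on each of which
\begin{equation}\label{e:holder}
|t-t'|\le C|x-x'|^\sigma
\end{equation}
with fixed \(C\) and \(\sigma>1\).

We can arrange that the projection of each piece to \(\Omega\) has dimension at most one. This is clear for the points of \(Z\). At a singular point, \(\{Q=0\}\) is contained in a line. Hence, near \(x\), the set \(\{u^t=0\}\) lies in \(x+\mathcal C\), where \(\mathcal C\) is one of finitely many double cones of half-opening \(\pi/4\). We subdivide so that \(\mathcal C\) and the radius of this neighborhood are fixed on each piece, and the projection has diameter smaller than this radius. If \((x,t)\) and \((x',t')\) lie in one piece and \(t\le t'\), then \(u^t(x')=0\), so \(x'-x\in\mathcal C\). The projection therefore lies in a Lipschitz graph.

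By~\eqref{e:holder}, the parameters occurring in a piece form a set of dimension at most \(1/\sigma<1\). We discard all of them. Moreover, by Lemmas~\ref{l:nondegeneracy} and~\ref{l:sectors}, every blow-up is positive in a sector of opening larger than \(\pi/d\). So every free-boundary point has a positive exponent, and~\eqref{e:cleaning} with \(y=x\) shows that it belongs to \(\Gamma(u^t)\) for only one \(t\). We also discard the countably many \(t\) for which \(\Gamma(u^t)\) meets \(Z_0\).

\smallskip\noindent
\emph{Step 2: the remaining blow-ups.}
Fix a remaining \(t\). Away from \(Z\), all points of \(\Gamma(u^t)\) are regular, and \(\Gamma(u^t)\) is an analytic curve by Theorem~\ref{t:classical}. Let \(x\in\Gamma(u^t)\cap Z\), and take the \(y_2\)-axis tangent to \(Z\) at \(x\). Then \(P=cy_1^{2m}\) with \(c>0\) and \(m\ge1\), and \(d=2m+2\). Choosing \(\psi\) proportional to \(y_1^d\), we have
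\[
\gamma(\theta)=c'\bigl(e^{-i\theta}\cos\theta\bigr)^{2m+1},\qquad c'>0 .
\]
Since \((x,t)\notin\mathcal S\), Lemma~\ref{l:cleaning}(a) shows that each positivity arc \((\alpha,\beta)\) of \(Q\) has length at most \(\pi/(2m+1)\). By Lemma~\ref{l:sectors}, \(\gamma(\alpha)=\gamma(\beta)\). Hence \(|\cos\alpha|=|\cos\beta|\), this number is nonzero because \(\beta-\alpha<\pi\), and
\[
e^{i(2m+1)(\beta-\alpha)}=\frac{\cos\beta}{\cos\alpha}=\pm1 .
\]
It follows that \(\beta-\alpha=\pi/(2m+1)\) and \(\cos\beta=-\cos\alpha\). Thus \(\{Q>0\}\) consists of one or two sectors of this opening, bisected by the \(y_2\)-axis.

If there are two sectors, then \(u^t>0\) on \(Z\setminus\{x\}\) near \(x\). So \(t\) is a local maximum value of the function
\[
T(y):=\sup\bigl(\{0\}\cup\{t':u^{t'}(y)=0\}\bigr),\qquad y\in Z .
\]
A function on a separable metric space has only countably many local maximum values, and we discard these too.

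\smallskip\noindent
\emph{Step 3: the free boundary near a corner.}
Now \(\{Q>0\}\) is a single sector, and \(P>0\) on its two sides. By Proposition~\ref{p:unique} and Lemma~\ref{l:nondegeneracy}, in \(B_2\setminus B_{1/2}\) the rescaled free boundaries converge to these sides in the Hausdorff sense. The rescaled contact sets eventually contain any compact set disjoint from the closed sector.

We use Caffarelli's theorem in its quantitative form~\cite{C77,C98} (see~\cite{Bl} for variable forcing). For a positive Lipschitz forcing and small \(s\), if the contact set contains a disk of radius \(s/4\) inside the disk \(B_s(y)\) around a free-boundary point \(y\), then the free boundary is a \(C^1\) graph in \(B_{s'}(y)\). Here \(s'\) and the \(C^1\) modulus depend only on \(s\) and on the bounds for the forcing. Consequently the rescaled free boundaries are single graphs over the two sides and converge to them in \(C^1\). Near \(x\), the set \(\Gamma(u^t)\) therefore consists of two arcs that are \(C^1\) up to \(x\), tangent to the sides, and meet \(Z\) only at \(x\).

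We conclude that \(\Gamma(u^t)\) is a compact one-dimensional topological manifold in which the points of \(Z\) are isolated. This proves (i) and (ii).
\end{proof}

\begin{remark}[Persistence of corners]\label{r:corner}
Take \(\Omega=B_1\), \(g=0\), and \(f=x_1^2\), which corresponds to the concave obstacle \(\varphi=-x_1^4/12\). Since \(u^t\le t\), Lemma~\ref{l:nondegeneracy} gives \(u^t(0)=0\) for small \(t\). As \(u^t>0\) near \(\partial B_1\), the free boundary meets \(\{x_1=0\}\). By Theorem~\ref{thm:generic}, it has a corner of opening \(\pi/3\) for almost every small \(t\). The same argument applies to every sufficiently small \(g\ge0\). Generic smoothness of the free boundary thus fails as soon as \(\Delta\varphi<0\) is relaxed to \(\Delta\varphi\le0\), even for polynomial obstacles.
\end{remark}

\begin{remark}
Two questions are not answered here. We do not know whether blow-ups at zeros of \(f\) are unique when \(n\ge3\). In the plane, we do not know whether the contact set of \emph{every} solution with analytic \(f\) has locally finitely many components. Theorem~\ref{thm:main} shows that their boundaries have locally finite total length, and that they can accumulate at a point only along finitely many directions.
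\end{remark}

\end{document}
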